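\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\J}{\mathbb J}
\newcommand{\X}{\mathbf X}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Rc}{\mathcal R}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\m}{\mathfrak m}
\newcommand{\tf}{\mathfrak t}
\newcommand{\eps}{\varepsilon}
\newcommand{\Reg}{\mathrm{Reg}\,}
\newcommand{\Sing}{\mathrm{Sing}\,}
\newcommand{\vol}{\mathrm{vol}\,}
\newcommand{\Ad}{\mathrm{Ad}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\fp}{fp}
\DeclareMathOperator{\dist}{dist}

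\begin{document}

\title[Complete singular equivariant asymptotics]{Complete singular equivariant asymptotics for the momentum map. Residue formulae for compact group actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\X$ be a symplectic manifold with a Hamiltonian action of a compact connected Lie group. We show that the oscillatory integrals whose phase is the momentum map have a complete asymptotic expansion at every value, regular or singular, and that only integer powers occur, without logarithms. We determine exactly which powers occur, compute the leading term, and express all coefficients through the strata of the reduced space. Such an expansion was known for circle actions. As an application, we extend the residue formula for singular reductions beyond basic differential forms.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

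\section{Introduction}

Let $(\X,\omega)$ be a symplectic manifold of dimension $2n$ on which a compact connected Lie group $G$ of dimension $d$ acts with equivariant momentum map $\J:\X\to\g^*$. This paper is concerned with the generalized Witten integrals
\begin{equation}\label{eq:I}
I_\varsigma(\mu;a)=\int_\X\int_\g e^{i(\J(\eta)-\varsigma)(X)/\mu}\,a(\eta,X)\,dX\,d\eta,\qquad \mu\to0^+,
\end{equation}
where $\varsigma\in\g^*$, $d\eta$ is the Liouville measure, and $a$ is a smooth amplitude. Following Witten \cite{Wit} and Jeffrey and Kirwan \cite{JK}, such integrals are used to relate the equivariant cohomology of $\X$ to the reduced space $\X_{red}=\Omega/G$, $\Omega=\J^{-1}(0)$. At a regular value $\varsigma$ the stationary phase theorem applies. At a singular value the critical set is in general singular. Resolution of singularities then yields an expansion in terms $\mu^\alpha(\log\mu)^p$ with rational $\alpha$, see \cite{Mal}, but does not tell which of them are present.

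For the cotangent bundle $\X=T^*M$ of a connected Riemannian $G$-manifold, Ramacher \cite[Theorem 6]{Ram} proved by a partial desingularization that
\begin{equation}\label{eq:Ram}
I_0(\mu;a)=(2\pi\mu)^\kappa L_0+O\big(\mu^{\kappa+1}(\log\mu)^{\Lambda-1}\big).
\end{equation}
Here $\kappa$ is the dimension of a principal orbit in $M$, $\Lambda$ is the maximal length of a chain of isotropy types, and $L_0$ is an integral over the regular part of $\Omega$. He deduced a residue formula for basic forms when $\kappa=d$, and left open the full expansion, which is needed for more general forms. An extension of that residue formula to general symplectic manifolds was announced in \cite{KKR}. K\"uster and Ramacher \cite{KR} later obtained a complete expansion of \eqref{eq:I} for $G=S^1$, and Delarue, Ioos and Ramacher \cite{DIR} derived a Riemann--Roch formula for singular circle reductions. When the integrand comes from an equivariantly closed form, localization is available, and expansions for general $G$ are due to Paradan \cite{Par} and Jeffrey, Kiem, Kirwan and Woolf \cite[Section 9]{JKKW}. For general amplitudes, as far as we know, the structure of the expansion has remained open both for tori of higher rank and for non-Abelian groups.

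In this paper, we shall determine the expansion for every $\X$, $G$ and $\varsigma$. By Theorem \ref{thm:main}, the function $I_0(\mu;a)$ is \emph{smooth up to} $\mu=0$, and
\[
I_0(\mu;a)\sim\sum_{j\ge k}\mu^jA_j(a),\qquad k=\tfrac12(\dim\X-\dim\X_{red}).
\]
If $k\geq1$, none of the distributions $A_j$, $j\ge k$, vanishes. The leading one is an explicit integral over the top stratum of $\Omega$. The others are obtained by taking finite parts of ordinary stationary phase coefficients along the strata, and a stratum of $\X_{red}$ of dimension $2l$ enters only from the order $\mu^{n-l}$ on. Arbitrary values $\varsigma$ are treated in Corollary \ref{cor:shift}. For $\X=T^*M$ one has $k=\kappa$, so that the remainder in \eqref{eq:Ram} is $O(\mu^{\kappa+1})$, and this is optimal.

As a consequence, we express the Jeffrey--Kirwan residue of any compactly supported equivariant cohomology class $\rho$ in terms of the strata of $\Omega$. Suppose that the top stratum has finite stabilizers, and that near the other strata the polynomial degree of $\rho$ is less than half the codimension of the singular part of $\X_{red}$. Then there are no singular contributions, and Theorem \ref{thm:res} gives
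\[
(-2\pi i)^d\int_{\Reg\X_{red}}\frac{e^{-i\omega_{red}}\mathcal K(\rho)}{|H|}=\frac1{|W|\,\vol T}\Res^\varsigma\Big(\Phi^2\sum_Fu_F\Big),
\]
in the notation of Section \ref{sec:res}. Basic forms correspond to degree zero, and the degree bound cannot be improved.

No singularities are resolved in the proof. As in \cite{JK}, we pass to a maximal torus by Weyl's integration formula, and as in \cite{KR}, we use the local normal form and Whitney's theorem on even functions. This leads to an integral over an orthant, as in the Duistermaat--Heckman theory of linear torus actions \cite{GLS}, whose smoothness in $\mu$ is seen by subdividing the orthant. The passage to the torus obscures the geometry of $\Omega$. We recover it by a scaling argument, which is effective because there are no logarithms.

\section{The momentum map and its normal form}

Our sign conventions are those of \cite{Ram}. Thus $\widetilde X$ generates the flow $\eta\mapsto e^{-tX}\cdot\eta$, and $J_X=\J(\cdot)(X)$ satisfies $dJ_X+\iota_{\widetilde X}\omega=0$. An $\Ad(G)$-invariant inner product identifies $\g^*$ with $\g$, and fixes measures on the subspaces of $\g$ and on the closed subgroups of $G$. Let $\A$ be the space of smooth functions $a(\eta,X)$ that vanish for $\eta$ outside a compact set and are rapidly decreasing in $X$ together with all derivatives. Supports will always refer to the variable $\eta$. We write $I=I_0$ and assume that $\Omega\ne\emptyset$.

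Let $\eta\in\Omega$, and put $H=G_\eta$, $\h=\g_\eta$, $\m=\h^\perp$. The symplectic slice $(\g\cdot\eta)^\omega/\g\cdot\eta$ splits as $V\oplus E$, where $V$ is the subspace annihilated by $\h$ and $E$ is its symplectic complement. Give both an invariant compatible Hermitian structure, and write
\[
\dim\m=m,\qquad\dim V=2l,\qquad\dim E=2N,\qquad\text{so that}\quad m+N=n-l.
\]
The $H$-action on $E$ has the momentum map $Q:E\to\h^*$, $Q_B(w)=\frac12\omega(Bw,w)$. By the normal form theorem of Marle and Guillemin--Sternberg \cite[Section 2]{SL}, an invariant neighborhood of $G\cdot\eta$ is isomorphic to a neighborhood of the zero section in $G\times_H(\m^*\times V\times E)$, where
\begin{equation}\label{eq:nf}
\J[g,\xi,v,w]=g\cdot(\xi+Q(w)),\qquad\omega=\omega_{V\oplus E}-d\langle\xi+Q(w),g^{-1}dg\rangle.
\end{equation}
Such a neighborhood, given by a product of small balls in $\m^*$, $V$ and $E$, will be called a \emph{chart}. To compute $\omega^n$ we may restrict \eqref{eq:nf} to the vectors with $g^{-1}dg\in\m$. There $d\xi$ occurs only in the term $\langle d\xi\wedge g^{-1}dg\rangle$, and hence
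\begin{equation}\label{eq:liou}
d\eta=dg\,d\xi\,dv\,dw/\vol H.
\end{equation}

\begin{lemma}\label{lem:strata}
In a chart around $\eta$ one has $\Omega=\{\xi=0,\,Q(w)=0\}$. The number $l$ attached to a point of this set equals $l(\eta)$ if $w=0$, and is larger if $w\neq0$.
\end{lemma}
\begin{proof}
The first claim follows from \eqref{eq:nf}. At $[1,0,v,w]\in\Omega$ the isotropy algebra is $\h_w$, and the slice is $V\oplus(\h w)^\omega/\h w$, the complement being taken in $E$. This settles the case $w=0$. If $w\ne0$, then $w\in(\h w)^\omega$ because $Q(w)=0$, and $w\notin\h w$ because $\h$ acts by skew-symmetric maps. Thus $\h_w$ annihilates both $V$ and the non-zero class of $w$.
\end{proof}

Let $\Omega_l\subset\Omega$ be the set of points with a given $l$. By the lemma, it is a closed submanifold of the open set
\[
\X_l=\X\setminus(\Omega_0\cup\dots\cup\Omega_{l-1}),
\]
and is given in a chart around any of its points by $\xi=w=0$. The quotient $\Omega_l/G$ is a symplectic orbifold of dimension $2l$. Its components are the infinitesimal orbit type strata of that dimension, compare \cite[Section 3]{MS}. Let $n_0$ be the largest $l$ that occurs, so that $\dim\X_{red}=2n_0$, and put
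\[
k=n-n_0,\qquad\Reg\Omega=\Omega_{n_0},\qquad\Sing\Omega=\Omega\setminus\Reg\Omega,\qquad\Reg\X_{red}=\Reg\Omega/G.
\]
Lemma \ref{lem:strata} shows that $\Reg\Omega$ is open in $\Omega$, and that $Q^{-1}(0)=\{0\}$ at its points. Hence $|Q(w)|\geq\delta|w|^2$ there for some $\delta>0$, and the iterated integral
\begin{equation}\label{eq:avg}
\langle a\rangle(\eta)=(2\pi)^{\dim G\cdot\eta}\int_{E}\Big[\int_{\g_\eta}e^{iQ_B(w)}a(\eta,B)\,dB\Big]dw,\qquad\eta\in\Reg\Omega,
\end{equation}
converges. Finally, let $d\nu$ be the product on $\Reg\Omega$ of the Liouville measure of the quotient with the measure on the orbits given by the inner product on $\g_\eta^\perp$. In a chart, $d\nu=dg\,dv/\vol H$.

\section{Equivariant asymptotics in the linear case}

We call a family of linear functionals $a\mapsto T(\mu;a)$, $\mu>0$, \emph{regular} if $T(\cdot\,;a)$ extends to a smooth function on $[0,\infty)$, each derivative of which is bounded by a continuous seminorm of $a$, locally uniformly in $\mu\ge0$. If $a_y$ depends smoothly on a parameter $y$, then $T(\mu;a_y)$ is jointly smooth in $(\mu,y)$. The following observation accounts for the absence of logarithms.

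\begin{lemma}\label{lem:cone}
Let $\ell:\R^N\to\R^p$ be linear, and $\R_+=[0,\infty)$. Then
\[
f\longmapsto\int_{\R^N_+}f\big(x,\ell(x)/\mu\big)\,dx
\]
is a regular family on the Schwartz space $\Sc(\R^N_+\times\R^p)$.
\end{lemma}
\begin{proof}
Cut $\R_+^N$ along the kernels of the non-zero components of $\ell$, and triangulate the pieces. Up to a null set, $\R^N_+$ is then a finite disjoint union of simplicial cones, each of which is mapped by $\ell$ into a closed orthant of $\R^p$. Let $e_1,\dots,e_N$ generate one of these cones, numbered so that $\ell(e_j)\neq0$ exactly for $j\le r$. There is no cancellation inside an orthant, so that
\[
\Big|\sum_{j\le r}u_j\ell(e_j)\Big|\ge\delta|u|,\qquad u\in\R^r_+,
\]
for some $\delta>0$. Substituting $x=\mu\sum_{j\le r}u_je_j+\sum_{j>r}y_je_j$, we find that the integral over the cone is
\[
\mu^r|\det(e_1,\dots,e_N)|\int_{\R^r_+\times\R^{N-r}_+}f\Big(\mu\sum_{j\le r}u_je_j+\sum_{j>r}y_je_j,\ \sum_{j\le r}u_j\ell(e_j)\Big)du\,dy.
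\]
The first argument of $f$ has norm at least a fixed multiple of $|y|$, and the second has norm at least $\delta|u|$. Differentiation in $\mu$ only produces derivatives of $f$ and polynomials in $u$. Every $\mu$-derivative of the integrand is therefore rapidly decreasing in $(u,y)$, uniformly for $\mu\geq0$, with bounds given by seminorms of $f$.
\end{proof}

\begin{proposition}\label{prop:lin}
Let a compact Lie group $H$ act unitarily on $E$ with quadratic momentum map $Q$. Then
\[
I^E(\mu;b)=\int_E\int_\h e^{iQ_B(w)/\mu}\,b(w,B)\,dB\,dw
\]
is a regular family on $\Sc(E\times\h)$.
\end{proposition}
\begin{proof}
We may assume $H$ to be connected. Let $\mathfrak s$ be the Lie algebra of a maximal torus of $H$. By Weyl's integration formula and the equivariance of $Q$,
\[
I^E(\mu;b)=\int_E\int_{\mathfrak s}e^{iQ_Y(w)/\mu}\,b_1(w,Y)\,dY\,dw,
\]
where $b_1(w,Y)$ is a constant multiple of $\det(\mathrm{ad}\,Y|_{\h/\mathfrak s})\int_Hb(hw,\Ad(h)Y)\,dh$. This is again a Schwartz function. Choose unitary coordinates $w_j=\sqrt{2x_j}\,e^{i\vartheta_j}$ which diagonalize the torus. Then $Q(w)|_{\mathfrak s}=\ell(x)$ for a linear map $\ell:\R^N\to\mathfrak s^*$, and $dw=dx\,d\vartheta$. Consequently,
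\[
I^E(\mu;b)=\int_{\R^N_+}f\big(x,\ell(x)/\mu\big)dx,\qquad f(x,\zeta)=\int_{[0,2\pi]^N}\int_{\mathfrak s}e^{i\zeta(Y)}b_1(w,Y)\,dY\,d\vartheta.
\]
As a function of $\zeta$ and of the radii $r_j=\sqrt{2x_j}$, which we allow to be negative, $f$ is a Schwartz function that is even in each $r_j$. The operator $\partial_{x_j}=r_j^{-1}\partial_{r_j}$ acts continuously on the space of such functions, since $r^{-1}F'(r)=\int_0^1F''(\tau r)\,d\tau$ for even $F$. Hence $b\mapsto f$ maps continuously into $\Sc(\R^N_+\times\mathfrak s^*)$, and Lemma \ref{lem:cone} applies.
\end{proof}

\section{Asymptotics in the general case. The contribution of a stratum}

\begin{proposition}\label{prop:smooth}
The family $I(\mu;\cdot)$ is regular on $\A$.
\end{proposition}
\begin{proof}
With $\check a(\eta,\zeta)=\int_\g e^{i\zeta(X)}a(\eta,X)\,dX$ we have
\begin{equation}\label{eq:off}
I(\mu;a)=\int_\X\check a\big(\eta,\J(\eta)/\mu\big)\,d\eta.
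\end{equation}
If $a$ is supported off $\Omega$, this is $O(\mu^\infty)$ together with all derivatives. By a partition of unity, we may therefore assume that $a$ is supported in a chart. For $Z\in\m$, $B\in\h$ and $\zeta\in\m^*$ put
\begin{align*}
b(\xi,v,w;Z,B)&=\frac1{\vol H}\int_Ga\big([g,\xi,v,w],\Ad(g)(Z+B)\big)\,dg,\\
\check b(\xi,v,w;\zeta,B)&=\int_\m e^{i\zeta(Z)}\,b(\xi,v,w;Z,B)\,dZ.
\end{align*}
By \eqref{eq:nf} and \eqref{eq:liou}, $I(\mu;a)$ is the integral of $e^{i(\xi(Z)+Q_B(w))/\mu}\,b$. The substitution $\xi=\mu\zeta$ gives
\begin{equation}\label{eq:red}
I(\mu;a)=\mu^mI^E(\mu;b_\mu),\qquad b_\mu(w,B)=\int_{V\times\m^*}\check b(\mu\zeta,v,w;\zeta,B)\,dv\,d\zeta.
\end{equation}
Since $b_\mu\in\Sc(E\times\h)$ depends smoothly on $\mu\geq0$ and continuously on $a$, the assertion follows from Proposition \ref{prop:lin}.
\end{proof}

We set $A_j(a)=\partial_\mu^jI(0;a)/j!$. These are continuous functionals on $\A$ which vanish on amplitudes supported off $\Omega$. To compute them, we shall isolate one stratum at a time.

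Call an invariant smooth function $q\geq0$ on $\X_l$ \emph{adapted to} $\Omega_l$ if $q+|\J|^2$ vanishes exactly on $\Omega_l$ and has non-degenerate transversal Hessian there. Within a chart around a point of $\Omega_l$, the function $|w|^2/2$ is adapted. A global example is obtained by patching the functions $|\xi|^2+|w|^2$ in such charts and the constant $1$ on $\X_l\setminus\Omega_l$ with an invariant partition of unity. This example is locally comparable to $\dist(\cdot,\Omega_l)^2$.

\begin{proposition}\label{prop:two}
Let $q$ be adapted to $\Omega_l$, let $\chi\in\Sc(\R)$, and let $a\in\A$ be supported in $\X_l$. Then
\[
\mathcal I(s,t)=t^{l-n}\,I\big(st;\chi(q/t)\,a\big),\qquad s,t>0,
\]
extends to a smooth function on $[0,\infty)^2$.
\end{proposition}
\begin{proof}
Let $s$ and $t$ be bounded. If $q>0$ on the support of $a$, then $t^{l-n}\chi(q/t)a$ is a smooth $\A$-valued function of $t\geq0$, and Proposition \ref{prop:smooth} applies. If $\J\ne0$ on the support, \eqref{eq:off} shows that all derivatives of $\mathcal I$ are $O((st)^\infty)$. We may thus assume that $a$ is supported in a small chart around a point of $\Omega_l$. There $q=q(\xi,v,w)$, and $|\J|^2=|\xi|^2+O(|w|^4)$, so that
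\begin{equation}\label{eq:low}
q+|\xi|^2\geq\delta|w|^2
\end{equation}
for some $\delta>0$. Put $t=\lambda^2$, and replace $w$ by $\lambda w$ in \eqref{eq:red}. Since $Q$ is quadratic and $m+N=n-l$, we obtain $\mathcal I(s,\lambda^2)=s^mI^E(s;b_{s,\lambda})$ with
\begin{equation}\label{eq:bsl}
b_{s,\lambda}(w,B)=\int_{V\times\m^*}\chi(\tilde q)\,\check b(s\lambda^2\zeta,v,\lambda w;\zeta,B)\,dv\,d\zeta,\qquad\tilde q=\lambda^{-2}q(s\lambda^2\zeta,v,\lambda w).
\end{equation}
The function $q$ vanishes to second order along $\xi=w=0$. By Taylor's formula, $\tilde q$ is therefore a quadratic form in $(s\lambda\zeta,w)$ whose coefficients are smooth functions of $(s\lambda^2\zeta,v,\lambda w)$. In particular, it is smooth through $\lambda=0$, and on the support of the integrand its derivatives are polynomially bounded in $(\zeta,w)$. Moreover, \eqref{eq:low} gives $\delta|w|^2\le\tilde q+s^2\lambda^2|\zeta|^2$.

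Now $\chi$ is rapidly decreasing in $\tilde q$, and $\check b$ in $(\zeta,B)$. Hence all derivatives of the integrand in \eqref{eq:bsl} are rapidly decreasing in $(\zeta,w,B)$, locally uniformly in $s\geq0$ and $\lambda\in\R$. Thus $b_{s,\lambda}\in\Sc(E\times\h)$ is smooth in $(s,\lambda)$, and so is $I^E(s;b_{s,\lambda})$ by Proposition \ref{prop:lin}. This function is even in $\lambda$, because $b_{s,-\lambda}(w,B)=b_{s,\lambda}(-w,B)$ and $Q$ is even. By Whitney's theorem on even functions \cite{Whi}, it is smooth in $t=\lambda^2$.
\end{proof}

If $t^pf(t)$ extends smoothly to $t=0$ for some $p\in\mathbb N$, we denote by $\fp_tf$ the constant term of the Laurent expansion of $f$ at $0$, and call it the \emph{finite part}. Take $\chi(x)=e^{-x}$ for $x\geq0$ and $t=\mu/s$ in Proposition \ref{prop:two}. For fixed $s>0$ we get
\begin{equation}\label{eq:Gamma}
I(\mu;e^{-sq/\mu}a)\sim\sum_{j\geq n-l}\mu^j\,\Gamma_{j,l}(s;a),\qquad\Gamma_{j,l}(s;a)=\frac{s^{-j}}{r!}\,\partial_t^r\mathcal I(s,0),\quad r=j-n+l.
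\end{equation}
We define the \emph{contribution of the stratum} $\Omega_l$ by
\begin{equation}\label{eq:S}
S_{j,l}(a)=\fp_s\Gamma_{j,l}(s;a)\quad\text{if }j\geq n-l,\qquad S_{j,l}(a)=0\quad\text{if }j<n-l.
\end{equation}

The $\Gamma_{j,l}$ are ordinary stationary phase coefficients for the complex phase $J_X+isq$, taken along the smooth manifold
\[
\mathcal C_l=\{(\eta,X):\eta\in\Omega_l,\ X\in\g_\eta\}.
\]
Indeed, differentiate \eqref{eq:bsl} $2r$ times at $\lambda=0$, and insert the result into $I^E(s;\cdot)$. The integration over $\zeta$ turns powers of $\zeta$ into $Z$-derivatives at $Z=0$. The integration over $w$ is Gaussian with matrix $P/s$, where $P=\mathrm{Hess}_w(sq-iQ_B)$ has positive definite real part by \eqref{eq:low}. Therefore $\Gamma_{j,l}(s;a)$ is the integral over $\mathcal C_l$ of a differential operator of order at most $2r$ applied to $a$. For instance, if $a$ is supported in a chart and $q=|w|^2/2$, the phase is quadratic in $(\xi,Z,w)$, and
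\begin{equation}\label{eq:expl}
\Gamma_{j,l}(s;a)=\frac{(2\pi)^{n-l}}{r!}\int_{V\times\h}(\det P)^{-1/2}\Big[\Big(i\langle\partial_\xi,\partial_Z\rangle+\tfrac12\langle P^{-1}\partial_w,\partial_w\rangle\Big)^rb\Big](0,v,0;0,B)\,dv\,dB.
\end{equation}

\begin{proposition}\label{prop:fp}
In the situation of Proposition \ref{prop:two}, assume that $\chi(0)=1$. Then, as $t\to0$,
\[
A_j\big(\chi(q/t)a\big)=O(t^{n-l-j}),\qquad\fp_tA_j\big(\chi(q/t)a\big)=S_{j,l}(a).
\]
\end{proposition}
\begin{proof}
For any $\chi\in\Sc(\R)$ we have $I(\mu;\chi(q/t)a)=t^{n-l}\mathcal I(\mu/t,t)$, and therefore
\[
A_j\big(\chi(q/t)a\big)=t^{n-l-j}\,\partial_s^j\mathcal I(0,t)/j!.
\]
This proves the estimate and the existence of the finite part. The latter vanishes if $r=j-n+l<0$, and otherwise equals $\partial_s^j\partial_t^r\mathcal I(0,0)/(j!\,r!)$. For $\chi(x)=e^{-x}$ this is $S_{j,l}(a)$, by \eqref{eq:Gamma}.

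It remains to see that the finite part vanishes whenever $\chi(0)=0$. In this case $\chi(x)=x\chi_1'(x)$ for $x\geq0$, where $\chi_1\in\Sc(\R)$ is any function equal to $-\int_x^\infty\chi(y)\,dy/y$ for $x\geq0$. Then $A_j(\chi(q/t)a)=-t\partial_tA_j(\chi_1(q/t)a)$, and $t\partial_t$ annihilates the constant term of a Laurent expansion.
\end{proof}

\begin{example}
For $S^1$ acting on $\C^2$ with weights $\pm1$, formula \eqref{eq:expl} reads $\Gamma_{2,0}(s;a)=4\pi^2\int a(0,B)(s^2+B^2)^{-1}dB$. The first contribution of the origin is thus $4\pi^2$ times Hadamard's finite part of $\int a(0,B)B^{-2}dB$. It occurs at the order $\mu^2$, as in \cite[Theorem 1.1]{KR}.
\end{example}

\section{Statement of the main result}

Fix $\chi\in C_c^\infty(\R)$ equal to $1$ near $0$, and for each $l$ a function $q_l$ adapted to $\Omega_l$. Put $f_l=1-\chi(q_l/t_l)$, $t_l>0$. If $a$ is supported in $\X_l$, then $f_la$ is supported in $\X_{l+1}$. For an empty stratum we take $f_l=1$ and $S_{j,l}=0$.

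\begin{theorem}\label{thm:main}
Let $\X$ be a $2n$-dimensional symplectic manifold with a Hamiltonian action of a compact connected Lie group. Let $\Omega\neq\emptyset$, $\dim\X_{red}=2n_0$ and $k=n-n_0$.
\begin{enumerate}
\item For every $a\in\A$, the integral $I(\mu;a)$ extends to a smooth function of $\mu\in[0,\infty)$. For every $p>k$ there is a continuous seminorm $\|\cdot\|_p$ on $\A$ such that
\[
\Big|I(\mu;a)-\sum_{j=k}^{p-1}\mu^jA_j(a)\Big|\le\mu^p\|a\|_p,\qquad0<\mu\le1.
\]
\item With $\langle a\rangle$ as in \eqref{eq:avg}, the leading coefficient is the absolutely convergent integral
\begin{equation}\label{eq:lead}
A_k(a)=\int_{\Reg\Omega}\langle a\rangle\,d\nu.
\end{equation}
One has $A_k\ne0$. If $k\geq1$, then $A_j\neq0$ for all $j\geq k$.
\item All coefficients are given in terms of the contributions \eqref{eq:S} of the strata by
\begin{equation}\label{eq:nest}
A_j(a)=S_{j,0}(a)+\fp_{t_0}\Big[S_{j,1}(f_0a)+\fp_{t_1}\Big[\cdots+\fp_{t_{n_0-1}}S_{j,n_0}(f_{n_0-1}\cdots f_0a)\Big]\Big].
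\end{equation}
Here $S_{j,l}$ vanishes for $j<n-l$, and otherwise depends only on the jet of order $2(j-n+l)$ of the amplitude along $\mathcal C_l$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition \ref{prop:fp}, every $a$ supported in $\X_l$ satisfies
\begin{equation}\label{eq:rec}
A_j(a)=S_{j,l}(a)+\fp_{t_l}A_j(f_la),\qquad A_j(a)=\lim_{t_l\to0}A_j(f_la)\quad\text{if }j<n-l.
\end{equation}
For $l=n_0$ the amplitude $f_la$ is supported off $\Omega$, so that $A_j(f_la)=0$. Iterating the first identity proves (3). If $j<k$, all terms in \eqref{eq:nest} vanish. Thus (1) follows from Proposition \ref{prop:smooth} and Taylor's formula.

To prove (2), let $a$ first be supported in a chart around a point of $\Reg\Omega$. Replacing $w$ by $\sqrt\mu\,w$ in \eqref{eq:red} gives
\[
\mu^{-k}I(\mu;a)=\int_E\Big[\int_\h e^{iQ_B(w)}b_\mu(\sqrt\mu\,w,B)\,dB\Big]dw.
\]
Since $|Q(w)|\geq\delta|w|^2$, the inner integral is rapidly decreasing in $w$, uniformly in $\mu\leq 1$. Also $b_0(0,B)=(2\pi)^m\int_Vb(0,v,0;0,B)\,dv$. Dominated convergence now yields \eqref{eq:lead}, which therefore holds for all $a$ supported in $\X_{n_0}$.

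Next, let $\sigma_0(X)=e^{-|X|^2/2}$ and $0\le u\in C_c^\infty(\X)$. Then $\langle\sigma_0\rangle>0$, and by \eqref{eq:off} the integral $I(\mu;u\sigma_0)$ is monotone in $u$. For $u'\in C_c^\infty(\X_{n_0})$ with $0\le u'\le u$ it follows that
\[
\int u'\langle\sigma_0\rangle\,d\nu=A_k(u'\sigma_0)\le A_k(u\sigma_0).
\]
Hence $u\langle\sigma_0\rangle$ is integrable, and $A_k\ne0$. For general $a$, the Fourier transform of $a(\eta,\cdot)|_{\g_\eta}$ is $O((1+|\zeta|)^{-n-1})$, uniformly in $\eta$. By homogeneity, $\vol\{|Q|\le r\}=r^N\vol\{|Q|\le1\}$ with $N\le n$. Therefore
\[
|\langle a\rangle|\le C\,\vol\{|Q|\le1\}\le C'\langle\sigma_0\rangle
\]
with constants independent of $\eta$, and $\langle a\rangle$ is integrable. Formula \eqref{eq:lead} for $a$ supported in $\X_l$ now follows by descending induction on $l$, from the second identity in \eqref{eq:rec} and dominated convergence. The case $l=0$ is the assertion.

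Finally, put $\psi(\eta,X)=\J(\eta)(X)$. Then $I(\mu;\psi a)=i\mu^2\partial_\mu I(\mu;a)$, that is,
\begin{equation}\label{eq:psi}
A_{j+1}(\psi a)=ij\,A_j(a).
\end{equation}
Thus $A_j\neq0$ implies $A_{j+1}\neq0$ for $j\geq1$.
\end{proof}

\begin{remark}
The finite parts in \eqref{eq:nest} are nested: each bracket has a Laurent expansion as a whole, and we do not claim this for its summands separately. The individual terms depend on the functions $q_l$, while $A_j$ does not. For circle actions the singular part consists of fixed points only, and \cite{KR} arranges the terms so that no regularization is needed on the top stratum.
\end{remark}

Other values of the momentum map are handled by the shifting trick.

\begin{corollary}\label{cor:shift}
Let $\varsigma\in\J(\X)$, and let $\mathcal O$ be its coadjoint orbit. Then $I_\varsigma(\mu;a)$ is smooth on $[0,\infty)$, and
\[
I_\varsigma(\mu;a)\sim\sum_{j\geq k_\varsigma}\mu^jA_j^\varsigma(a),\qquad k_\varsigma=n+\tfrac12\dim\mathcal O-\tfrac12\dim\big(\J^{-1}(\varsigma)/G_\varsigma\big).
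\]
The leading coefficient is non-zero, and so are all the others if $k_\varsigma\geq1$. They are given by \eqref{eq:lead} and \eqref{eq:nest} for the manifold $\X\times\mathcal O$ and the amplitude $\tilde a$ defined below.
\end{corollary}
\begin{proof}
Give $\X\times\mathcal O$ the symplectic structure with momentum map $(\eta,\varsigma')\mapsto\J(\eta)-\varsigma'$. Its reduced space at $0$ is $\J^{-1}(\varsigma)/G_\varsigma$. With $\vol\mathcal O$ the Liouville volume, put
\[
\tilde a(\eta,g\cdot\varsigma,X)=\frac1{\vol\mathcal O\,\vol G_\varsigma}\int_{G_\varsigma}a\big((gh)^{-1}\eta,\Ad(gh)^{-1}X\big)\,dh.
\]
By equivariance, $I_\varsigma(\mu;a)$ equals the integral $I_0(\mu;\tilde a)$ formed on $\X\times\mathcal O$, and Theorem \ref{thm:main} applies. If $a=u\sigma_0$ with $u\geq0$, then $\tilde a=\tilde u\sigma_0$ with $\tilde u\geq0$, and $u$ can be chosen so that $\tilde u>0$ at a given point of the top stratum. Hence $A^\varsigma_{k_\varsigma}\neq0$. The remaining coefficients are non-zero by \eqref{eq:psi}, with $\psi=(\J-\varsigma)(X)$.
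\end{proof}

\begin{corollary}\label{cor:cot}
Let $G$ act isometrically on a connected Riemannian manifold $M$ with principal orbits of dimension $\kappa$, and let $\X=T^*M$. Then $k=\kappa$, and
\[
I(\mu;a)=(2\pi\mu)^\kappa\int_{\Reg\Omega}\int_{\g_\eta}a(\eta,X)\,dX\,d\nu(\eta)+O(\mu^{\kappa+1}).
\]
If $\kappa\geq1$, the remainder is not $o(\mu^{\kappa+1})$ for all $a\in C_c^\infty(T^*M\times\g)$.
\end{corollary}
\begin{proof}
Near a principal orbit, $M\simeq G/H\times\R^{n-\kappa}$. The points of $\Omega$ over this set have orbits of dimension $\kappa$ and slice $T^*\R^{n-\kappa}$ with trivial action, so that $E=0$ and $l=n-\kappa$.

These points are dense in $\Omega$. Indeed, the geodesic $\gamma$ with initial covector $\eta\in\Omega\cap T_x^*M$ is normal to $G\cdot x$. For small $t>0$, the invariant function $f=\dist(\cdot,G\cdot x)^2/(2t)$ is smooth near $\gamma(t)$, and $df_{\gamma(t)}$ is dual to $\dot\gamma(t)$, hence close to $\eta$. The graph of $df$ lies in $\Omega$, and the principal orbits are dense in $M$.

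Now $\Reg\Omega$ is open in $\Omega$, and $\dim E$ and $\dim G\cdot\eta$ are locally constant on it. Hence $k=\kappa$, $E=0$ and $\dim G\cdot\eta=\kappa$ on all of $\Reg\Omega$. The assertions follow from Theorem \ref{thm:main}, since $C_c^\infty(T^*M\times\g)$ is dense in $\A$.
\end{proof}

\section{Residue formulae}\label{sec:res}

An equivariant form is an equivariant polynomial map $\rho$ from $\g$ to the differential forms on $\X$, and $D\rho(X)=(d-\iota_{\widetilde X})\rho(X)$. By the \emph{degree} of $\rho$ we shall mean its polynomial degree in $X$. For $\rho$ of compact support put
\[
L_\rho(X)=\int_\X e^{i(J_X-\omega)}\rho(X),\qquad\big(e^{-i\omega}\rho(X)\big)_{[2n]}=\sum_ra_r(\eta,X)\,d\eta,
\]
where $a_r$ is homogeneous of degree $r$ in $X$. By Stokes' theorem, $L_{D\rho}=0$. For an invariant $\sigma\in\Sc(\g)$ with $\sigma(0)=1$, the Witten integral is
\begin{equation}\label{eq:W}
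\mathcal W_\rho(\eps)=\int_\g L_\rho(X)\,\sigma(\eps X)\,dX=\sum_r\eps^{-d-r}I(\eps;a_r\sigma).
\end{equation}
By Theorem \ref{thm:main} it has a Laurent expansion, whose constant term is
\[
\Rc_\sigma(\rho)=\sum_rA_{d+r}(a_r\sigma).
\]

Let $T$ be a maximal torus with Lie algebra $\tf$ and Weyl group $W$. Let $\Phi$ be the product of the positive roots, normalized so that $\Phi(Y)^2=\det(\mathrm{ad}\,Y|_{\g/\tf})$. Suppose that $D\rho=0$. For generic $Y\in\tf$, the Berline--Vergne formula (\cite[Theorem 7.13]{BGV}, and \cite[Section 2]{Ram} for compact supports) states that
\[
L_\rho(Y)=\sum_Fu_F(Y),\qquad u_F(Y)=(-2\pi)^{\mathrm{rk}\,NF/2}\,e^{iJ_Y(F)}\int_F\frac{e^{-i\omega}\rho(Y)}{\chi_{NF}(Y)}.
\]
Here $F$ runs over the components of the fixed point set of $T$, and $\chi_{NF}$ is the equivariant Euler form of the normal bundle. It follows that the Fourier transform $U(\xi)=\int_\tf e^{-i\xi(Y)}\Phi^2L_\rho\,dY$ is polynomial on each component of the complement of finitely many affine hyperplanes \cite[Proposition 3.6]{JK}. Call $\varsigma\in\tf^*$ \emph{generic} if it lies neither on one of these hyperplanes through $0$ nor on a Weyl wall. The residue is then
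\[
\Res^\varsigma\Big(\Phi^2\sum_Fu_F\Big)=\lim_{t\to0^+}U(t\varsigma).
\]

Choose a $W$-invariant $\phi\in C_c^\infty(\tf^*)$ of integral one, supported close to $W\cdot\varsigma$. Its Fourier transform $\hat\phi$ is the restriction to $\tf$ of an invariant function $\sigma_\varsigma\in\Sc(\g)$. Indeed, invariant test functions $h$ on $\g^*$ satisfy $\Phi\,\hat h|_\tf=C\,(\Phi h|_{\tf^*})^\wedge$ with a constant $C\ne0$ \cite[Lemma 3.4]{JK}. Since $\phi$ vanishes near the Weyl walls, we can define such an $h$ by $C\Phi h|_{\tf^*}=\Phi(-i\partial)\phi$, and take $\sigma_\varsigma=\hat h$.

Finally, fix an invariant metric on $\X$ compatible with $\omega$, with almost complex structure $\mathcal J$. On the open set $\X^{lf}$ where the action is locally free, the map $R:X\mapsto\widetilde X_\eta$ is injective, and $\theta=(R^*R)^{-1}R^*$ is a connection form. Let $\mathcal K(\rho)$ be the horizontal part of $\rho(d\theta)$. This is Cartan's representative of the image of $\rho$ under the Kirwan map. We write $H$ for the generic stabilizer on each component of $\Reg\X_{red}$.

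\begin{theorem}\label{thm:res}
Let $\rho$ be an equivariantly closed form of compact support, and let $\varsigma\in\tf^*$ be generic.
\begin{enumerate}
\item One has
\[
\frac{\vol G}{|W|\,\vol T}\Res^\varsigma\Big(\Phi^2\sum_Fu_F\Big)=\sum_rA_{d+r}(a_r\sigma_\varsigma),
\]
with $A_{d+r}$ given by \eqref{eq:nest}. The stratum $\Omega_l$ contributes only to the terms with $r\geq n-d-l$.
\item Assume that $G$ acts locally freely on $\Reg\Omega$. Let $2c$ be the codimension of $\Sing\Omega/G$ in $\X_{red}$, and assume that $\rho$ has degree less than $c$ in a neighborhood of $\Sing\Omega$. Then
\begin{equation}\label{eq:res}
(-2\pi i)^d\int_{\Reg\X_{red}}\frac{e^{-i\omega_{red}}\mathcal K(\rho)}{|H|}=\frac1{|W|\,\vol T}\Res^\varsigma\Big(\Phi^2\sum_Fu_F\Big),
\end{equation}
the integral being absolutely convergent. In particular, the residue does not depend on $\varsigma$.
\end{enumerate}
\end{theorem}

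If $\Sing\Omega$ is empty, there is no condition on $\rho$, and \eqref{eq:res} is the formula of \cite{JK}. For $\X=T^*M$ and basic $\rho$ it is \cite[Theorem 7]{Ram}, up to the normalization of the restriction map. For the proof we need the following

\begin{lemma}\label{lem:basic}
Let $\alpha$ be a basic form defined near $\Reg\Omega$, and $(e^{-i\omega}\alpha)_{[2n]}=a_0\,d\eta$. Then on $\Reg\X_{red}$
\[
a_0\,\omega_{red}^{n_0}/n_0!=(-i)^k\big(e^{-i\omega_{red}}\alpha\big)_{[2n_0]}.
\]
\end{lemma}
\begin{proof}
At $\eta\in\Reg\Omega$ the tangent space is the symplectic direct sum $(\m\oplus\m^*)\oplus E\oplus V$. Contraction with $\m$ annihilates $\alpha_\eta$. So does contraction with $E=\h E$, as one sees by differentiating $\iota_{\widetilde B}\alpha=0$ at $\eta$ for $B\in\h$. In the top degree part of $e^{-i\omega}\alpha$, all covectors dual to $\m$ and $E$ must therefore come from $e^{-i\omega}$. This produces $(-i)^{m+N}$ times the Liouville form of $\m\oplus\m^*\oplus E$, and $m+N=k$.
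\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:res}]
Take $\sigma=\sigma_\varsigma$. By Weyl's integration formula,
\[
\mathcal W_\rho(\eps)=\frac{\vol G}{|W|\,\vol T}\int_{\tf^*}U(\eps\xi)\,\phi(\xi)\,d\xi.
\]
As $U$ is $W$-invariant, the last integral tends to the residue. The limit of $\mathcal W_\rho$ must equal its constant term $\Rc_\sigma(\rho)$, which proves (1).

In (2) we have $k=d$ and $\Reg\Omega=\Omega\cap\X^{lf}$, while $n_0-l\geq c$ for each singular stratum $\Omega_l$. We may assume that $\Sing\Omega\neq\emptyset$, since otherwise no estimates are needed below. We shall compute $\Rc_\sigma(\rho)$ in five steps. All estimates refer to the points of $\X^{lf}$ in a fixed compact subset of $\X$.

\emph{Step 1. Orders.} Let $\varkappa$ be the Hilbert--Schmidt norm of $\theta$. It is invariant, bounded below, and comparable to the inverse of the smallest singular value of $R$. We say that a tensor has \emph{order} $e$ if its $j$-th covariant derivative is $O(\varkappa^{e+j})$ for all $j$. For the orthogonal projection $\Pi=R\theta$ one has
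\begin{align*}
\nabla\theta&=-\theta(\nabla R)\theta+\theta\theta^*(\nabla R)^*(1-\Pi),\\
\nabla\Pi&=(1-\Pi)(\nabla R)\theta+\theta^*(\nabla R)^*(1-\Pi).
\end{align*}
By induction on $j$, $\theta$ has order $1$ and $\Pi$ has order $0$. Let $X_1,\dots,X_d$ be an orthonormal basis of $\g$, with coordinates $X^b$. An equivariant form $\tau=\sum_\gamma X^\gamma\tau_\gamma$ is said to have \emph{weight} $e$ if each $\tau_\gamma$ has order $e-2|\gamma|$. Thus smooth forms of degree less than $c$ have weight $2c-2$.

The vector fields $\mathfrak X_b=-\mathcal J\theta^*X_b$ have order $1$ and satisfy $dJ_{X_{b'}}(\mathfrak X_b)=\delta_{bb'}$. Hence the operators $N_ba=i\,\mathrm{div}(a\mathfrak X_b)$ raise orders by $2$. Put
\[
\D\tau=(2\pi)^d\sum_\gamma N_1^{\gamma_1}\cdots N_d^{\gamma_d}a_\gamma,\qquad(e^{-i\omega}\tau_\gamma)_{[2n]}=a_\gamma\,d\eta.
\]
Then $\D\tau=O(\varkappa^e)$ if $\tau$ has weight $e$.

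If $\tau$ has compact support in $\X^{lf}$, where $\J$ is a submersion, the push-forwards $\J_*(a_\gamma\,d\eta)$ are smooth. By Fourier inversion, $\mathcal W_\tau(\eps)$ tends to $(2\pi)^d\sum_\gamma(i\partial)^\gamma\J_*(a_\gamma\,d\eta)(0)$. Now $i\partial_b\J_*(a\,d\eta)=\J_*(N_ba\,d\eta)$, and $\J_*(a\,d\eta)(0)=\int a\,d\nu$ by \eqref{eq:liou}. Consequently,
\begin{equation}\label{eq:D}
\Rc_\sigma(\tau)=\int_{\Reg\Omega}\D\tau\,d\nu.
\end{equation}
Both sides vanish for forms supported off $\Omega$. So \eqref{eq:D} holds for every compactly supported $\tau$ that vanishes near $\Sing\Omega$.

\emph{Step 2. The function $\varkappa^{2c-2}$ is $\nu$-integrable near every point of $\Omega_l$.} This is clear for $l=n_0$, and we use descending induction. In a chart around a point of a singular stratum $\Omega_l$ we have $d\nu=dg\,dv\,\delta(Q(w))\,dw/\vol H$, where $H$ is now the stabilizer of that point. Under $w\mapsto\lambda w$ this measure is homogeneous of degree $2N-2\dim\h=2(n_0-l)\geq2c$. At $[1,0,v,w]$ the map $R$ sends $Z+B$ to $-(Z,0,0,Bw)\in\m\oplus\m^*\oplus V\oplus E$. Therefore $\varkappa(v,\lambda w)\le C\lambda^{-1}\varkappa(v,w)$ for $0<\lambda\le1$.

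By Lemma \ref{lem:strata}, a compact shell $\{|v|\le\delta,\ \delta/2\le|w|\le\delta\}$ meets only higher strata, so that the integral over it is finite. The integral over its image under $w\mapsto2^{-p}w$ is then $O(4^{-p})$, and we sum over $p\geq0$.

\emph{Step 3. Formula \eqref{eq:D} holds for all compactly supported $\tau$ of degree less than $c$ near $\Sing\Omega$.} After subtracting a form that vanishes near $\Sing\Omega$, we may assume the degree to be less than $c$ everywhere. We prove the claim for $\tau$ supported in $\X_l$ by descending induction, the case $l=n_0$ being Step 1.

Let $l<n_0$, and take $q_l$ locally comparable to $\dist(\cdot,\Omega_l)^2$. Since $n-l-(d+r)\geq1$ for $r<c$, Proposition \ref{prop:fp} shows that $\Rc_\sigma(\chi(q_l/t)\tau)=O(t)$. By induction, \eqref{eq:D} holds for $(1-\chi(q_l/t))\tau$. The $j$-th derivatives of $\chi(q_l/t)$ are $O(t^{-j/2})$, and are supported where $\dist(\cdot,\Omega_l)=O(\sqrt t)$. There $\varkappa^{-1}=O(\sqrt t)$, because $R$ is smooth and not injective on $\Omega_l$. Thus $\chi(q_l/t)$ has order $0$, uniformly in $t$. By Step 2, we can let $t\to0$ under the integral.

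\emph{Step 4. Cartan's homotopy.} We follow \cite[Chapter 5]{GS}. On the equivariant forms over $\X^{lf}$ consider
\[
K=\sum_b\theta^b\partial_{X^b},\qquad\Delta=-(DK+KD)=\sum_b\big(X^b\partial_{X^b}+\theta^b\iota_{\widetilde X_b}\big)-\sum_bd\theta^b\,\partial_{X^b}.
\]
The first sum in $\Delta$ is diagonalizable, with eigenvalue the polynomial degree plus the vertical degree. The second lowers the polynomial degree. Let $r$ be the degree of $\rho$, and put
\[
p(x)=\prod_{e=1}^{r+d}(1-x/e)^{r+1}=1-xp_1(x).
\]
Then $\Delta^{r+1}$ annihilates $p(\Delta)\rho$. Looking at the terms of highest polynomial degree, we conclude that $p(\Delta)\rho$ is constant in $X$ and horizontal, hence basic. As $\mathcal K\circ\Delta=0$ and $\mathcal K$ fixes basic forms, $p(\Delta)\rho=\mathcal K(\rho)$. Since $\Delta$ commutes with $D$,
\[
\rho-\mathcal K(\rho)=D\beta,\qquad\beta=-Kp_1(\Delta)\rho.
\]
The operator $\sum\theta^b\iota_{\widetilde X_b}$ is the derivation defined by $\Pi$. So $\Delta$ preserves weights, while $K$ lowers them by $1$. Near $\Sing\Omega$, the forms $\mathcal K(\rho)$ and $\beta$ therefore have the weights $2c-2$ and $2c-3$.

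\emph{Step 5. Conclusion.} The invariant cut-off functions $h_t=\chi(t\varkappa^2)$ have order $0$ uniformly in $t$, and $h_t\beta$ has compact support in $\X^{lf}$. By \eqref{eq:D},
\[
0=\Rc_\sigma\big(D(h_t\beta)\big)=\int_{\Reg\Omega}\D\big(h_t(\rho-\mathcal K(\rho))+dh_t\wedge\beta\big)\,d\nu.
\]
The integrand is $O(\varkappa^{2c-2})$ uniformly in $t$, and tends to $\D(\rho-\mathcal K(\rho))$ as $t\to0$. Steps 2 and 3 and Lemma \ref{lem:basic} now give
\[
\Rc_\sigma(\rho)=\int_{\Reg\Omega}\D\mathcal K(\rho)\,d\nu=(-2\pi i)^d\,\vol G\int_{\Reg\X_{red}}\frac{e^{-i\omega_{red}}\mathcal K(\rho)}{|H|},
\]
with absolute convergence. Together with (1), this is \eqref{eq:res}.
\end{proof}

\begin{remark}
The degree bound in (2) is sharp. Let $S^1$ act on $\C P^n$, $n\geq2$, with weights $(0,-1,1,\dots,1)$, and let $\J$ vanish at $\eta=[1:0:\dots:0]$. Then $\Sing\Omega=\{\eta\}$ and $c=n-1$. For $\rho(X)=X^{n-1}$, the term $u_\eta$ is a non-zero multiple of $1/X$, whose Fourier transform jumps at $0$. The other fixed components contribute to $U$ a polynomial near $0$. The residues for $\varsigma>0$ and $\varsigma<0$ thus differ, and \eqref{eq:res} fails for at least one of them. In particular, the independence of $\varsigma$ stated in \cite[Section 4]{Ram} requires a restriction on $\rho$.

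Beyond the degree bound, the singular contributions are given by part (1). We have not identified them with characteristic numbers, as is done for circle actions in \cite{DIR}.
\end{remark}

For basic forms, the assumption of finite stabilizers can be dropped altogether.

\begin{corollary}
Let $\rho=\alpha+D\tau$, where $\alpha$ is closed and basic, and $\alpha$ and $\tau$ have compact support. Take $\sigma=\sigma_0$ in \eqref{eq:W}. Then, for any Hamiltonian action,
\[
\lim_{\eps\to0}\eps^{d-k}\,\mathcal W_\rho(\eps)=(-i)^k\int_{\Reg\X_{red}}\frac{\vol G}{\vol H}\,\langle\sigma_0\rangle\,e^{-i\omega_{red}}\alpha,
\]
where the factor $\langle\sigma_0\rangle\,\vol G/\vol H$ is positive and locally constant.
\end{corollary}
\begin{proof}
One has $\mathcal W_\rho(\eps)=\mathcal W_\alpha(\eps)=\eps^{-d}I(\eps;a_0\sigma_0)$, and the assertion follows from \eqref{eq:lead} and Lemma \ref{lem:basic}.
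\end{proof}

\begin{thebibliography}{99}

\bibitem{BGV} N. Berline, E. Getzler and M. Vergne, \emph{Heat kernels and Dirac operators}, Springer, 1992.

\bibitem{DIR} B. Delarue, L. Ioos and P. Ramacher, \emph{A Riemann--Roch formula for singular reductions by circle actions}, arXiv:2302.09894.

\bibitem{GLS} V. Guillemin, E. Lerman and S. Sternberg, \emph{Symplectic fibrations and multiplicity diagrams}, Cambridge University Press, 1996.

\bibitem{GS} V. Guillemin and S. Sternberg, \emph{Supersymmetry and equivariant de Rham theory}, Springer, 1999.

\bibitem{JKKW} L. Jeffrey, Y.-H. Kiem, F. Kirwan and J. Woolf, \emph{Cohomology pairings on singular quotients in geometric invariant theory}, Transform. Groups \textbf{8} (2003), 217--259.

\bibitem{JK} L. Jeffrey and F. Kirwan, \emph{Localization for nonabelian group actions}, Topology \textbf{34} (1995), 291--327.

\bibitem{KKR} P. Konstantis, B. K\"uster and P. Ramacher, \emph{Singular oscillatory integrals in equivariant cohomology. Residue formulae for basic differential forms on general symplectic manifolds}, arXiv:1606.00421.

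\bibitem{KR} B. K\"uster (Delarue) and P. Ramacher, \emph{Asymptotic expansion of generalized Witten integrals for Hamiltonian circle actions}, J. Symplectic Geom. \textbf{19} (2021), 1281--1337; arXiv:1910.04752.

\bibitem{Mal} B. Malgrange, \emph{Int\'egrales asymptotiques et monodromie}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{7} (1974), 405--430.

\bibitem{MS} E. Meinrenken and R. Sjamaar, \emph{Singular reduction and quantization}, Topology \textbf{38} (1999), 699--762.

\bibitem{Par} P.-E. Paradan, \emph{The moment map and equivariant cohomology with generalized coefficients}, Topology \textbf{39} (2000), 401--444.

\bibitem{Ram} P. Ramacher, \emph{Singular equivariant asymptotics and the momentum map. Residue formulae in equivariant cohomology}, arXiv:1310.1687. Numbers refer to the version of October 2013.

\bibitem{SL} R. Sjamaar and E. Lerman, \emph{Stratified symplectic spaces and reduction}, Ann. of Math. (2) \textbf{134} (1991), 375--422.

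\bibitem{Whi} H. Whitney, \emph{Differentiable even functions}, Duke Math. J. \textbf{10} (1943), 159--160.

\bibitem{Wit} E. Witten, \emph{Two dimensional gauge theories revisited}, J. Geom. Phys. \textbf{9} (1992), 303--368.

\end{thebibliography}

\end{document}
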